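\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Volume bounds and the full curvature tensor]{Codimension two and codimension four volume bounds for the full curvature tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We prove a priori estimates for the full curvature tensor that require no lower volume bound. On a complete $n$-manifold with nonnegative Ricci curvature, the $L^p$ mean of $|\Rm|$ over a ball $B_R$ is at most $C(n)R^{n-2}/\vol(B_R)$, for some $p=p(n)>0$. Hence Gromov's volume bound conjecture remains true when the scalar curvature is replaced by $|\Rm|$. On an Einstein manifold we prove the same estimate for $|\Rm|^2$ with $R^{n-4}$ in place of $R^{n-2}$. This is a collapsed counterpart of the codimension four estimates of Cheeger--Naber and Jiang--Naber. The dependence on the radius and the volume is optimal in both cases.

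\tableofcontents

\section{Introduction}

Under a lower bound on the Ricci curvature, additional curvature is paid for with volume. The Bishop--Gromov theorem is the first instance of this principle. In 1986 Gromov \cite[2.A(b)]{Gro} conjectured a much stronger one, which was proved in 2026 independently by Ge \cite{Ge}, Kong--Zhu \cite{KZ} and Antonelli \cite{Ant}; see also Koirala \cite{Koi}.

\begin{theorem}[Gromov's volume bound conjecture]\label{thm:gromov}
If $(M^n,g)$ is complete with $\Ric\ge0$ and $\Sc\ge1$, then $\vol(B_R(x))\le C(n)R^{n-2}$ for all $x\in M$ and $R>0$.
\end{theorem}

For positive bi-Ricci curvature the corresponding growth is linear. This was shown by Antonelli--Xu \cite{AX} for $n\le5$. Zhou--Zhu \cite{ZZ} obtained the optimal constant for non-compact manifolds with $n\le7$, and Zhu \cite{Zhu} did so in all dimensions. The papers \cite{Ant,Koi} treat all the intermediate curvatures of Brendle--Hirsch--Johne \cite{BHJ}.

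Behind these results lies the hope that a Ricci bound controls curvature in an integral sense. Petrunin \cite{Pet} proved $\int_{B_R}|\Rm|\le C(n)R^{n-2}$ when the sectional curvature is nonnegative. Yau \cite[Problem 9]{Yau} and Naber \cite[Conjecture 3.5]{Nab} asked for such a bound on $\int_{B_R}\Sc$ when $\Ric\ge0$. It fails, by the collapsing examples of Hao--Zhu \cite{HZ}, Xu \cite{Xu} and Cheng \cite{Che}. Under a lower volume bound, Jiang and Naber estimated the Ricci tensor in $L^p$ for $p<1$; see \cite[Theorem 2.17]{Nab}.

The situation for Einstein manifolds is parallel. If $\vol(B_R)\ge vR^n$, then the work of Cheeger--Naber \cite{CN} and Jiang--Naber \cite{JN} gives $\int_{B_R}|\Rm|^2\le C(n,v)R^{n-4}$. Without the volume assumption this is false, even for the metrics of Gibbons--Hawking \cite{GH}. The regularity theorems for collapsed Einstein manifolds of Cheeger--Tian \cite{CT} and Naber--Zhang \cite{NZ} assume an $L^2$ curvature bound in dimension four, or a topological condition. This leaves the following question.

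\begin{ques}
Does a Ricci bound give any a priori control of the full curvature tensor when the manifold is allowed to collapse?
\end{ques}

Our main theorem gives an affirmative answer, with the optimal dependence on the volume. All manifolds in this paper are connected.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there are constants $p=p(n)>0$ and $C(n)$ with the following property. Let $(M^n,g)$ be complete, $x\in M$ and $R>0$.
\begin{enumerate}[(1)]
\item If $\Ric\ge-(n-1)R^{-2}$, then
\[
\vol(B_R(x))\cdot\Big(\fint_{B_R(x)}|\Rm|^{p}\Big)^{1/p}\le C(n)R^{n-2}.
\]
\item If $n\ge4$ and $\Ric=\lambda g$ with $|\lambda|\le(n-1)R^{-2}$, then
\[
\vol(B_R(x))\cdot\Big(\fint_{B_R(x)}|\Rm|^{2p}\Big)^{1/p}\le C(n)R^{n-4}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The two sides are comparable for all large $R$ on $\mathbb S^2\times\R^{n-2}$ in (1), and on $K3\times\R^{n-4}$ in (2). For $p=1$ the two estimates become the integral bounds that were just said to be false, so a smaller exponent is necessary. Our $p$ is small and comes from a compactness argument. We do not determine the best $p$ or the best $C(n)$.
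\end{remark}

\begin{corollary}\label{cor:growth}
Let $(M^n,g)$ be complete with $\Ric\ge0$, let $n\ge3$, and let $\gamma\in(0,1]$.
\begin{enumerate}[(1)]
\item If $|\Rm|\ge1$ on a fraction $\gamma$ of the volume of $B_R(x)$, then $\vol(B_R(x))\le C(n,\gamma)R^{n-2}$. If moreover $M$ is Ricci-flat, then $\vol(B_R(x))\le C(n,\gamma)R^{n-4}$.
\item If $\vol(B_R(x))\ge vR^{\alpha}$, then outside a fraction $\gamma$ of the volume of $B_R(x)$ we have $|\Rm|\le C(n,\gamma,v)R^{n-2-\alpha}$. If moreover $M$ is Ricci-flat, then there $|\Rm|\le C(n,\gamma,v)R^{(n-4-\alpha)/2}$.
\end{enumerate}
\end{corollary}

Thus Theorem \ref{thm:gromov} does not depend on the scalar curvature: any component of the curvature tensor forces the same loss of two dimensions. For Ricci-flat manifolds, where scalar curvature gives no information, four dimensions are lost.

We now describe the proof. Antonelli \cite{Ant}, building on the rescaling theorem of Kapovitch--Wilking \cite{KW}, passes from a ball to a smaller ball that almost splits one more line, with a controlled change of the volume ratio. We turn this into a covering argument that accounts for the whole ball. It reduces an $L^p$ estimate to the case of almost split balls (Proposition \ref{prop:main}).

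The main difficulty comes after this reduction. An almost split ball can be arbitrarily collapsed, and its singular regions can be almost dense. For part (1) of Theorem \ref{thm:main}, the delicate components of $\Rm$ are those with exactly one index in the collapsed direction. We bound them linearly by the Hessians of the splitting functions, using a weak type $(1,1)$ estimate. For part (2), we cut off the singular regions at the scale of the collapsed fiber, and show that this costs only a bounded capacity. The outcome is the following estimate for harmonic functions.

\begin{theorem}\label{thm:third}
For every $n\ge3$ there are $p=p(n)>0$ and $C(n)$ such that the following holds. If $(M^n,g)$ is complete, $\Ric=\lambda g$ with $|\lambda|\le n-1$, and $u$ is harmonic on $B_{10}(x)$, then
\[
\vol(B_1(x))\cdot\Big(\fint_{B_1(x)}|\nabla^3u|^{2p}\Big)^{1/p}\le C(n)\fint_{B_{10}(x)}|\nabla^2u|^2 .
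\]
\end{theorem}

Theorem \ref{thm:main}(2) follows because, on an Einstein manifold, the third derivatives of $n-3$ independent functions determine the curvature.

The method also applies to the lower growth rates. Let $\mathcal K_j(y)$ be the minimum of $\big|\Ric|_W\big|+\big|\Rm|_W\big|$ over all $j$-planes $W\subset T_yM$.

\begin{theorem}\label{thm:inter}
Let $n\ge3$ and $0\le m\le n-2$. There are $p=p(n)>0$ and $C(n)$ such that every complete $(M^n,g)$ with $\Ric\ge-(n-1)R^{-2}$ satisfies
\[
\vol(B_R(x))\cdot\Big(\fint_{B_R(x)}\mathcal K_{m+1}^{\,p}\Big)^{\frac{n-m}{2p}}\le C(n)R^m .
\]
\end{theorem}

A positive lower bound on the $(m+1)$-intermediate curvature gives one on $\mathcal K_{m+1}$; for $m=1$ this is the bi-Ricci curvature. So the volume bounds of \cite{Ant,Koi} for $\Ric\ge0$ persist when the curvature hypothesis holds only on a definite fraction of the ball.

\section{Proof of main theorems}

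By scaling we take $R=1$. From now on $M$ is complete with $\Ric\ge-(n-1)$, and $C,c$ are positive constants depending only on $n$. If a ball of radius at most $1$ is rescaled to unit size, this assumption and the Einstein assumption are preserved. For $B=B_r(x)$ we write $tB=B_{tr}(x)$ and $\|h\|_{q,B}=(\fint_B|h|^q)^{1/q}$.

We use freely the Bishop--Gromov, Poincar\'e and Cheng--Yau inequalities, the weak type estimate for maximal functions, and the cutoff functions with bounded gradient and Laplacian from \cite{CC96}.

For $k\ge1$, call $B_r(x)$ \emph{$(k,\delta)$-split} if $r^2\Ric\ge-\delta$ and $B_{r/\delta}(x)$ is $\delta r$-close, in the pointed Gromov--Hausdorff sense, to a ball of the same radius in a product $\R^k\times Y$ of length spaces. It is \emph{split by $u$} if the $\R^k$-component of the approximation is $\delta r$-close to $u-u(x)$. It is \emph{$(k,\delta)$-wide} if $Y$ can be chosen to contain a point at distance at least $r/10$ from its base point. Every ball is regarded as $(0,\delta)$-split, with $Y=M$.

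For a map $u$ to $\R^k$, let $G_u=(\langle\nabla u_a,\nabla u_b\rangle)$. We say that $u$ is \emph{$\eta$-splitting} on $B_t(y)$ if it is harmonic there, $|\nabla u|\le C_0(n)$, and
\[
\fint_{B_t(y)}\big(|G_u-I|+t^2|\nabla^2u|^2\big)\le\eta .
\]
We need the following known facts.
\begin{enumerate}[(F1)]
\item Given $\eta$, if $\delta$ is small and $B_r(x)$ is $(k,\delta)$-split, then some map $u:B_{r/\eta}(x)\to\R^k$ is $\eta$-splitting on $B_t(x)$ for all $t\in[r,r/\eta]$ \cite{CC96}, \cite[Lemma 1.21]{CN}.
\item Given $\delta$, if $\eta$ is small, $r^2\Ric\ge-\eta$, and $u$ is as in (F1), then $B_r(x)$ is $(k,\delta)$-split by $u$ \cite[Lemma 2.1]{KW}.
\item Let $X=\R^k\times Y$ be a measured limit of manifolds with $\Ric\ge-(n-1)$, whose lower Ricci bounds tend to $0$ if $k\ge1$. If $Y$ is not a point, then at almost every point of $X$ the tangent cone is unique and is a Euclidean space of dimension at least $k+1$ \cite{CC97,Gi13,MN}.
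\item A limit along which the volume of the unit ball tends to $0$ has Hausdorff dimension at most $n-1$ \cite{CC97}. For small $\delta$, an $(n,\delta)$-split ball of radius $r$ has volume at least $cr^n$ \cite{Col}.
\item Given $b>0$, let $\delta$ be small. Suppose $\Ric=\lambda g$, $|\lambda|r^2\le n-1$, and $B_r(x)$ is $(n-1,\delta)$-split with volume at least $br^n$. Then on $B_{10r}(x)$ we have $|\Rm|\le C(n,b)r^{-2}$, and the injectivity radius is at least $c(n,b)r$. Indeed, a noncollapsed limit $\R^{n-1}\times Y$ has no singular points \cite{CC97}, so the convergence is smooth \cite{And}.
\end{enumerate}

\subsection*{Reduction to almost split balls}
Let $B$ have radius $r\le1$. We write $B'\prec B$ if $B'$ is centered in $B$ and has radius at most $r/2$. A set $E\subset B$ is \emph{$(\eps,A)$-thin} if it is covered by countably many balls $B_j\prec B$, of radii $r_j$, such that
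\[
\sum_j\vol(B_j)\le\eps\vol(B),\qquad \sum_j\frac r{r_j}\vol(B_j)\le A\vol(B).
\]

\begin{lemma}\label{lem:max}
Let $e\ge0$ be integrable on $2B$ and let $\tau>0$. Let $E$ be the set of $y\in B$ such that $t^2\fint_{B_t(y)}e>\tau t/r$ for some $t\le r/10$. Then $E$ is $(a,a)$-thin with $a=C\tau^{-1}r^2\fint_{2B}e$. If $h$ is Lipschitz and $|\nabla h|^2\le Ce$, then for $y\in B\setminus E$ and $t\le r/10$,
\[
\fint_{B_t(y)}\Big|h-\fint_{B_{r/10}(y)}h\Big|\le C\sqrt\tau .
\]
\end{lemma}

\begin{proof}
A ball $B_t(y)$ as in the definition of $E$ satisfies $(r/t)\vol(B_t(y))<\tau^{-1}r^2\int_{B_t(y)}e$. The Vitali covering lemma gives the first assertion. For $y\notin E$, the Poincar\'e inequality bounds the mean oscillation of $h$ on $B_t(y)$ by $C(\tau t/r)^{1/2}$. Summing over dyadic radii gives the second.
\end{proof}

\begin{lemma}\label{lem:all}
Given $\eps,\eta>0$ there is $\delta>0$ with the following property. For every $(k,\delta)$-split ball $B$ there are a harmonic map $u:100B\to\R^k$, defined also on $B_{r/\eta}(y)$ for all $y\in B$, and an $(\eps,\eps)$-thin set $E\subset B$, such that $|\nabla u|\le C_0$ and $u$ is $\eta$-splitting on $B_t(y)$ for all $y\in B\setminus E$ and $0<t\le r/\eta$. In particular $|G_u-I|\le\eta$ on $B\setminus E$.
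\end{lemma}

\begin{proof}
Take $u$ from (F1), with a parameter $\eta'\ll\tau\ll\eta$. For $t\ge r/10$ the conclusion follows from volume doubling. For smaller $t$ apply Lemma \ref{lem:max} with $e=|\nabla^2u|^2$ and $h=G_u$.
\end{proof}

The stopping argument in the next lemma follows \cite[Theorem 5.1]{KW} and \cite{Ant}.

\begin{lemma}\label{lem:stop}
Let $0\le k\le n-1$. Given $\eps,\delta'>0$ there is $\delta>0$ such that every $(k,\delta)$-split ball $B$ is covered by an $(\eps,\eps)$-thin set and by $(k,\delta')$-wide balls $B_i\prec B$, of radii $r_i$, with
\[
\sum_i\vol(B_i)\le C\vol(B),\qquad\sum_ir_i^k\le Cr^k .
\]
\end{lemma}

\begin{proof}
Take $u$ and $E$ from Lemma \ref{lem:all}; for $k=0$ take $u=0$ and $E=\emptyset$. For $y\in B\setminus E$ put
\[
s(y)=\max\big\{d(y,z):\ d(y,z)\le r/10,\ |u(y)-u(z)|\le\tfrac12d(y,z)\big\}.
\]
Since $k<n$, the differential of $u$ at $y$ has a kernel, so $s(y)>0$. By (F2), if $\eta$ is small then $B_{5s(y)}(y)$ is split by $u$ with as small an error as we wish. A point $z$ realizing the maximum is then at distance at least $s(y)/2$ from $y$ in the factor $Y$. So this ball is $(k,\delta')$-wide.

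Choose points $y_i$ such that the closed balls of radii $s_i=s(y_i)$ are disjoint and the balls $B_i=B_{5s_i}(y_i)$ cover $B\setminus E$. The first bound follows from doubling.

If $i\ne j$ and $d(y_i,y_j)\le r/10$, then $d(y_i,y_j)>s_i+s_j$. The maximality of $s_i$ gives $|u(y_i)-u(y_j)|>(s_i+s_j)/2$. Hence, for the centers lying in one ball of radius $r/20$, the Euclidean balls $B_{s_i/2}(u(y_i))$ are disjoint. They lie in a ball of radius $Cr$. Since $B$ is covered by $C$ balls of radius $r/20$, the second bound follows.
\end{proof}

\begin{lemma}\label{lem:gain}
Let $0\le k\le n-1$. Given $\eps,\delta>0$ there are $\delta',s_0>0$ such that every $(k,\delta')$-wide ball $B$ is covered by balls $B_i\prec B$ of a common radius at least $s_0r$, with the following properties. Their total volume is at most $C\vol(B)$, and those that are not $(k+1,\delta)$-split have total volume at most $\eps\vol(B)$.
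\end{lemma}

\begin{proof}
Suppose the statement fails for a sequence with $\delta',s_0\to0$. Rescale the radii to $1$ and pass to a limit $X=\R^k\times Y$, with its renormalized measure. Here $Y$ is not a point. By (F3), for small $s$ the set $Z\subset X$ of points of $B_2$ at which the $s$-ball is not $(k+1,\delta/10)$-split has measure as small as we wish. Fix such an $s$ with $(n-1)s^2\le\delta$.

Cover $B$ by the $s$-balls centered at a maximal $s$-separated subset. Their number is bounded, so we may assume that their centers converge. If infinitely many terms of such a sequence of balls are not $(k+1,\delta)$-split, then the limit of the concentric balls of radius $s/2$ lies in $Z$. These smaller balls are disjoint. So the balls that are not split eventually have total volume at most $\eps\vol(B)$, a contradiction.
\end{proof}

Fix $x\in M$, and let $\mathfrak B$ be the family of balls $B_r(y)$ with $d(x,y)+10r\le10$. If $B\in\mathfrak B$ and $B'\prec B$, then $B'\in\mathfrak B$.

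\begin{proposition}\label{prop:main}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $0\le m\le n-1$, let $\delta,A,q>0$, and let $\varphi\ge0$ be measurable on $B_{10}(x)$. Suppose that every $(m+1,\delta)$-split ball $B\in\mathfrak B$, of radius $r$, contains an $(\eps_0,A)$-thin set $E$ such that
\[
\|\varphi\,1_{B\setminus E}\|_{q,B}\le \frac{A\,r^m}{\vol(B)} .
\]
Then $\|\varphi\|_{p,B_1(x)}\le C_1/\vol(B_1(x))$, where $p>0$ and $C_1$ depend only on $n,\delta,A,q$.
\end{proposition}

\begin{proof}
By truncation and monotone convergence we may assume that $\varphi$ is bounded. Put
\[
\kappa(B)=\frac{r^m}{\vol(B)},\qquad N(B)=\kappa(B)^{-p}\fint_B\varphi^p .
\]
Since $\kappa\ge c$, the function $N$ is bounded on $\mathfrak B$. The part of $B$ covered by balls $B_i\prec B$ contributes at most $\sum\omega_iN(B_i)$ to $N(B)$, where
\[
\omega_i=\frac{\vol(B_i)}{\vol(B)}\Big(\frac{\kappa(B_i)}{\kappa(B)}\Big)^p,
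\qquad\frac{\kappa(B_i)}{\kappa(B)}\le C\Big(\frac r{r_i}\Big)^n .
\]
We estimate $\sum\omega_i$ for three kinds of families.
\begin{itemize}
\item For the cover of an $(\eps_0,A')$-thin set, H\"older's inequality gives $\sum\omega_i\le C^p\eps_0^{1-np}A'^{\,np}$. This is at most $2\eps_0$ for small $p$.
\item For the wide balls of Lemma \ref{lem:stop} with $k\le m$, the sum is at most $C$ when $p=0$. When $p=1$ it equals $\sum(r_i/r)^m\le C$. So it is at most $C$ for all $p\in[0,1]$.
\item For the balls of Lemma \ref{lem:gain}, the sum is at most $C(Cs_0^{-n})^p\le2C$ for small $p$. Those that are not split cover an $(\eps_0,\eps_0/s_0)$-thin set.
\end{itemize}
Let $D=D(n)\ge1$ bound the last two sums. It does not depend on the small parameters. Set $\eps_0=(4(2n+1)D^{2n})^{-1}$.

Starting from $\delta_{m+1}=\delta$, choose $\delta_m',\delta_m,\dots,\delta_0',\delta_0$ by applying Lemmas \ref{lem:gain} and \ref{lem:stop} alternately with $\eps=\eps_0$. Finally choose $p\le q$ so small that all the bounds above hold.

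Let $N_k$ and $N_k'$ be the suprema of $N$ over the $(k,\delta_k)$-split and the $(k,\delta_k')$-wide balls in $\mathfrak B$. In particular $N_0$ is the supremum over all of $\mathfrak B$. For $k\le m$ we have
\[
N_k\le DN_k'+2\eps_0N_0,\qquad N_k'\le DN_{k+1}+2\eps_0N_0,
\]
and the hypothesis gives $N_{m+1}\le A^p+2\eps_0N_0$. Hence $N_0\le D^{2n}A^p+N_0/2$. Since $N_0$ is finite, the proof is complete.
\end{proof}

\begin{corollary}\label{cor:nc}
There are $\theta_0,p_0>0$, depending only on $n$, such that for $0<\rho\le1$,
\[
\vol\big\{y\in B_1(x):\vol(B_\rho(y))\le\theta_0\rho^n\big\}\le C\Big(\frac{\rho}{\vol(B_1(x))}\Big)^{p_0}\vol(B_1(x)).
\]
\end{corollary}

\begin{proof}
Let $\varphi(y)=\rho^{-1}$ if $\vol(B_\rho(y))\le\theta_0\rho^n$, and $\varphi(y)=0$ otherwise. If $\theta_0$ is small, then by (F4) and Bishop--Gromov $\varphi$ vanishes on every $(n,\delta)$-split ball of radius $r\ge\rho$. On a ball $B$ of radius $r<\rho$ we have $\varphi\le r^{-1}\le Cr^{n-1}/\vol(B)$. Apply Proposition \ref{prop:main} with $m=n-1$.
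\end{proof}

For $e\ge0$ on $B_{10}(x)$, extended by zero, put $\mathcal Me(y)=\sup_{t\le11}\fint_{B_t(y)}e$. Then
\begin{equation}\label{eq:max}
\|\mathcal Me\|_{1/2,B_1(x)}\le C\fint_{B_{10}(x)}e,\qquad
\fint_{10B}e\le C\inf_B\mathcal Me\quad\text{for }B\in\mathfrak B .
\end{equation}

\subsection*{Einstein manifolds}

\begin{proof}[Proof of Theorem \ref{thm:third}]
Write $f=\nabla^2u$. Since $g$ is Einstein and $u$ is harmonic,
\begin{equation}\label{eq:lich}
\Delta f=\Rm*f .
\end{equation}

\medskip\noindent\emph{Step 1. Reduction.}
We shall find $\delta=\delta(n)$ with the following property. If $B=B_1(x)$ is $(n-1,\delta)$-split, $\theta=\vol(B)$ and $a=\|f\|_{2,10B}$, then there is an $(\eps_0,1)$-thin set $E$ such that
\begin{equation}\label{eq:claim}
\big\||\nabla f|^2\,1_{B\setminus E}\big\|_{2/5,B}\le Ca^2/\theta .
\end{equation}
Granting this, return to the general case and let $\varphi=|\nabla f|^2/\mathcal M(|f|^2)$, with $0/0=0$. By \eqref{eq:max} and the rescaled form of \eqref{eq:claim}, Proposition \ref{prop:main} applies to $\varphi$ with $m=n-2$. We may assume that the resulting exponent $p$ is at most $1/2$. Then
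\[
\big\||\nabla f|^2\big\|_{p/2,B_1}\le\|\varphi\|_{p,B_1}\|\mathcal M(|f|^2)\|_{p,B_1}\le\frac{C}{\vol(B_1)}\fint_{B_{10}}|f|^2,
\]
which is the theorem.

It remains to prove \eqref{eq:claim}, and we may assume $a>0$. By (F1) there is a harmonic map $v:10B\to\R^{n-1}$ with $|\nabla v|\le C_0$ and
\[
\fint_{10B}\big(|G_v-I|+|\nabla^2v|^2\big)\le\eta .
\]
Put $\rho=c_0\theta$. The small dimensional constants $c_0$ and $\eta$ are chosen in Step 3.

\medskip\noindent\emph{Step 2. A cutoff function of bounded capacity.}
Let $\{z_\alpha\}$ be a maximal $\rho$-separated subset of $M$. Fix a smooth function $\xi:\R^{n-1}\to[0,1]$, compactly supported in the unit ball and equal to $1$ on the ball of radius $1/2$. For $z_\alpha\in5B$ define
\begin{gather*}
s_\alpha=\rho\,\|\nabla^2v\|_{2,B_{\Lambda\rho}(z_\alpha)},\qquad
G_\alpha=\fint_{B_\rho(z_\alpha)}G_v,\\
\mu_\alpha=\rho^{-n}\int_{B_{10\rho}(z_\alpha)}\xi\Big(\frac{v-v(z_\alpha)}\rho\Big).
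\end{gather*}
By the gradient bound and doubling, $\mu_\alpha$ is comparable to $\rho^{-n}\vol(B_\rho(z_\alpha))$. Call $\alpha$ \emph{regular} if $s_\alpha<\eta_0$ and $|G_\alpha-I|<\eta_0$. In that case $v$ is $C(n,\Lambda)\eta_0$-splitting on $B_t(z_\alpha)$ for $t\in[\rho,\Lambda\rho]$.

The constants $b,\Lambda,\eta_0$ depend only on $n$ and are fixed as follows. By (F4) and compactness there are $\theta_1,\delta_1>0$ with this property: if $B_\rho(z)$ is $(n-1,\delta_1)$-split by $v$ and has volume at most $\theta_1\rho^n$, then
\begin{equation}\label{eq:dist}
\big||v(y)-v(y')|-d(y,y')\big|\le\rho\qquad\text{for }y,y'\in B_{20\rho}(z).
\end{equation}
Indeed, a collapsed limit of the form $\R^{n-1}\times Y$ must have $Y$ equal to a point. We take $\theta_1\ll\theta_0$. Choose $b>0$ so that $\mu_\alpha<2b$ implies $\vol(B_\rho(z_\alpha))\le\theta_1\rho^n$. Using (F2), choose $\Lambda\ge20$ large and then $\eta_0$ small so that for regular $\alpha$ the following hold:
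\begin{enumerate}[(a)]
\item if $\mu_\alpha<2b$, then \eqref{eq:dist} holds with $z=z_\alpha$;
\item if $\mu_\alpha>b$, then (F5) applies to $B_\rho(z_\alpha)$.
\end{enumerate}
We require $c_0$ to be so small that $\Lambda\rho\le1$ and that the Ricci hypothesis in (F2) holds at scale $\rho$.

Call $\alpha,\beta$ neighbors if $d(z_\alpha,z_\beta)\le4\rho$. The Poincar\'e inequality gives $|G_\alpha-G_\beta|\le Cs_\alpha$ for neighbors. We claim that also
\begin{equation}\label{eq:mu}
|\mu_\alpha-\mu_\beta|\le Cs_\alpha\qquad\text{if $\alpha$ is regular and }\mu_\alpha<2b .
\end{equation}
For $w\in\R^{n-1}$ with $|w-v(z_\alpha)|\le5\rho$, let
\[
\Psi(w)=\rho^{-n}\int_{B_{20\rho}(z_\alpha)}\xi\Big(\frac{v-w}\rho\Big).
\]
By \eqref{eq:dist}, the integrand is supported in $B_{7\rho}(z_\alpha)$, and we have $\Psi(v(z_\alpha))=\mu_\alpha$ and $\Psi(v(z_\beta))=\mu_\beta$. Write $\xi_i=(\partial_i\xi)((v-w)/\rho)$. Testing $\Delta v_j=0$ against the integrand gives $\sum_i\int\xi_i\,(G_v)_{ij}=0$. Therefore
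\[
\Big|\sum_i(G_\alpha)_{ij}\int\xi_i\Big|\le C\int_{B_{20\rho}(z_\alpha)}|G_v-G_\alpha|\le C\rho^ns_\alpha .
\]
Since $G_\alpha$ is close to $I$, we get $|\nabla\Psi|\le Cs_\alpha/\rho$, and \eqref{eq:mu} follows.

Let $\psi(t)=\min\{1,\max\{0,t\}\}$. Let $\zeta:M\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $3B$ and to $0$ outside $4B$. If $z_\alpha\in5B$ and $s_\alpha<\eta_0$, put
\[
\chi_\alpha=\zeta(z_\alpha)\,\psi\Big(2-\frac{2|G_\alpha-I|}{\eta_0}\Big)\,\psi\Big(\frac{\mu_\alpha}b-1\Big).
\]
Otherwise put $\chi_\alpha=0$. For neighbors in $5B$,
\begin{equation}\label{eq:diff}
|\chi_\alpha-\chi_\beta|\le C(s_\alpha+s_\beta)+|\zeta(z_\alpha)-\zeta(z_\beta)| .
\end{equation}
This is trivial if $s_\alpha$ or $s_\beta$ is at least $\eta_0$, so suppose both are smaller. If one of the indices is not regular, its middle factor vanishes, and the other middle factor is at most $Cs_\alpha$. If both are regular, their last factors differ only when $\mu_\alpha$ or $\mu_\beta$ is less than $2b$, and then \eqref{eq:mu} applies.

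Let $\{\phi_\alpha\}$ be a partition of unity such that $\phi_\alpha$ is $C\rho^{-1}$-Lipschitz and vanishes outside $B_{2\rho}(z_\alpha)$. Set $\chi=\sum\chi_\alpha\phi_\alpha$. By \eqref{eq:diff} and bounded overlap,
\begin{equation}\label{eq:cap}
\int_{2B}|\nabla\chi|^2\le C\eta\theta,\qquad\int_M|\nabla\chi|^2\le C\theta,
\end{equation}
with constants independent of $c_0$ and $\eta$.

\medskip\noindent\emph{Step 3. The exceptional set.}
If $z_\alpha\in3B$ and $\chi_\alpha<1$, then $s_\alpha\ge\eta_0$, or $|G_\alpha-I|>\eta_0/2$, or $\mu_\alpha<2b$. By Chebyshev's inequality, the balls $B_{\rho/2}(z_\alpha)$ of the first two kinds have total volume at most $C\eta\theta$. A ball of the third kind consists of points $y$ with $\vol(B_\rho(y))\le\theta_0\rho^n$. Corollary \ref{cor:nc}, applied to unit balls covering $4B$, now gives
\[
\vol(2B\cap\{\chi<1\})\le C(\eta+c_0^{p_0})\theta .
\]
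Fix $c_0$, and take $\eta$ small, so that $\fint_{B_{1/10}(y)}\chi\ge3/4$ for all $y\in B$. Apply Lemma \ref{lem:max} with $h=\chi$, $e=|\nabla\chi|^2$ and a small dimensional $\tau$. It gives $\chi\ge1/2$ on $B\setminus E$. By \eqref{eq:cap}, the set $E$ is $(\eps_0,1)$-thin once $\eta$ is small enough. This fixes $\eta$, and hence $\delta$.

\medskip\noindent\emph{Step 4. A Caccioppoli inequality.}
Let $U$ be the union of the balls $B_{2\rho}(z_\alpha)$ with $\chi_\alpha>0$. Each such $\alpha$ is regular and has $\mu_\alpha>b$. By (b), the Einstein metric has bounded geometry at scale $\rho$ near $z_\alpha$. Interior estimates for \eqref{eq:lich} give
\[
\sup_{B_{2\rho}(z_\alpha)}\big(|f|+\rho|\nabla f|\big)\le C\|f\|_{2,B_{10\rho}(z_\alpha)},
\]
and the same holds for $\nabla^2v$. In particular, if $\eta_0$ was chosen small enough, $G_v$ is close to $I$ at every point of $U$.

The commutator of second covariant derivatives of $\nabla v_j$ is $R(\cdot,\cdot)\nabla v_j$. Every nonzero component of $\Rm$ has an index in the hyperplane spanned by the $\nabla v_j$. Hence $|\Rm|\le C|\nabla^3v|$ on $U$. Summing over $\alpha$, we obtain
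\begin{equation}\label{eq:L2}
\int_U|\nabla f|^2\le C\rho^{-2}a^2\theta,\qquad\int_U|\Rm|^2\le C\rho^{-2}\theta .
\end{equation}

Let $\Phi=(|f|^2+a^2)^{1/2}$. Then $|\nabla\Phi|\le|\nabla f|$, and \eqref{eq:lich} gives
\[
\Delta\Phi\ge a^2\Phi^{-3}|\nabla f|^2-C|\Rm||f| .
\]
Multiply by $\chi$, which vanishes outside $U$, and integrate. By \eqref{eq:cap} and \eqref{eq:L2},
\[
\int\chi\,a^2\Phi^{-3}|\nabla f|^2\le\int_U|\nabla\chi||\nabla f|+C\int_U|\Rm||f|\le\frac{Ca\theta}\rho .
\]
Since $\chi\ge1/2$ on $B\setminus E$ and $\int_B\Phi^2\le Ca^2\theta$, H\"older's inequality yields
\[
\int_{B\setminus E}|\nabla f|^{4/5}\le Ca^{-4/5}\Big(\frac{a\theta}\rho\Big)^{2/5}(a^2\theta)^{3/5}=C\theta\Big(\frac{a^2}\rho\Big)^{2/5}.
\]
As $\rho=c_0\theta$, this is \eqref{eq:claim}.
\end{proof}

\subsection*{Lower Ricci bounds}
The next estimate is known; for a heat kernel approach see Cao--Cheng--Thalmaier \cite{CCT}. We include a short proof. The use of an obstacle problem in place of the Calder\'on--Zygmund decomposition is also not new; compare \cite{OSS}.

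\begin{lemma}\label{lem:weak}
For $k\in C_c^\infty(M)$ and $t>0$ we have $\vol\{|\nabla^2k|>t\}\le Ct^{-1}\int_M|k-\Delta k|$.
\end{lemma}

\begin{proof}
Put $q=k-\Delta k$, and let $\beta\in H^1(M)$ minimize
\[
\int_M\tfrac12\big(|\nabla\beta|^2+\beta^2\big)+t|\beta|-q\beta .
\]
Then $\beta-\Delta\beta+t\sigma=q$, where $|\sigma|\le1$. In particular $\beta\in W^{2,2}_{\rm loc}$. Almost everywhere on $\{\beta=0\}$ we have $\nabla^2\beta=0$, and so $t\sigma=q$ there.

Let $T=\max\{-1,\min\{1,\beta/s\}\}$. Comparing $\beta$ with $\beta-s'T$ and letting $s'\downarrow0$ gives $t\int|T|\le\int qT$. Letting $s\to0$, we get $t\vol\{\beta\ne0\}\le\int_{\{\beta\neq0\}}|q|$. Hence $t\int|\sigma|\le\int|q|$.

The function $h=k-\beta\in H^1(M)$ satisfies $h-\Delta h=t\sigma\in L^2$. The integrated Bochner formula gives $\int|\nabla^2h|^2\le Ct^2\int\sigma^2\le Ct\int|q|$. Since $\nabla^2k=\nabla^2h$ almost everywhere on $\{\beta=0\}$, Chebyshev's inequality finishes the proof.
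\end{proof}

Let $B=B_1(x)$ and suppose $M\ne30B$. For $1\le s\le10$, the Sobolev inequality for the normalized measure holds on $H_0^1(sB)$ with a dimensional constant \cite{SC}. Testing with truncations of $k$ gives Stampacchia's estimate
\begin{equation}\label{eq:stamp}
\|k\|_{1,sB}+\|\nabla k\|_{1,sB}\le C\|\Delta k\|_{1,sB}\qquad\text{for }k\in H^1_0(sB),\ \Delta k\in L^\infty .
\end{equation}
For any $k$ that is smooth near the closure of $3B$, it follows that
\begin{equation}\label{eq:local}
\|\nabla k\|_{1,2B}+\|\nabla^2k\|_{1/2,B}\le C\big(\|k\|_{1,3B}+\|\Delta k\|_{1,3B}\big).
\end{equation}
For the first term, write $k$ as a function in $H_0^1(3B)$ plus a harmonic function, and use \eqref{eq:stamp} with the mean value and gradient estimates. For the second, apply Lemma \ref{lem:weak} to $k$ times a cutoff function supported in $2B$.

The curvature tensor can be expressed through inner products of gradients, as in \cite{Gi19,LP}. The point of the next lemma is that the resulting bound is small as soon as three of the four functions have small Hessian energy.

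\begin{lemma}\label{lem:curv}
Let $B=B_1(x)$ and $M\neq30B$. Suppose $\Ric^+:=\Ric+Kg\ge0$, where $0\le K\le n-1$. Let $v_1,v_2,v_3,w$ be harmonic on $20B$, with gradients bounded by $C_0$, and put
\[
\mathcal E=K+\sum_{a=1}^3\fint_{10B}\big(|\nabla^2v_a|^2+\Ric^+(\nabla v_a,\nabla v_a)\big).
\]
Then $\mathcal E\le C$, and
\[
\big\|\langle R(\nabla v_1,\nabla v_2)\nabla v_3,\nabla w\rangle\big\|_{1/2,B}+\|\Ric(\nabla v_1,\nabla w)\|_{1,B}\le C\mathcal E^{1/2}.
\]
\end{lemma}

\begin{proof}
For harmonic functions $h,h'$, Bochner's formula reads
\begin{equation}\label{eq:boch}
\Delta\langle\nabla h,\nabla h'\rangle=2\langle\nabla^2h,\nabla^2h'\rangle+2\Ric(\nabla h,\nabla h').
\end{equation}
Integrating it against a cutoff function shows that, if $|\nabla h|\le C$, then $|\nabla^2h|^2+\Ric^+(\nabla h,\nabla h)$ has bounded mean on smaller balls. Thus $\mathcal E\le C$. By the Cauchy--Schwarz inequality for $\Ric^+$, for such an $h$ both terms on the right of \eqref{eq:boch} with $h'=v_a$ have $L^1$ mean at most $C\mathcal E^{1/2}$. This already proves the bound for the Ricci term.

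Write $X_a=\nabla v_a$, $W=\nabla w$, $g_{ab}=\langle X_a,X_b\rangle$ and $g_a=\langle X_a,W\rangle$. Let
\[
F=X_2g_1-X_1g_2=\nabla^2v_1(X_2,W)-\nabla^2v_2(X_1,W).
\]
For gradient fields we have $2\langle\nabla_{X_a}X_3,W\rangle=X_ag_3+Wg_{a3}-X_3g_a$. Inserting this into the definition of $R$ gives
\begin{equation}\label{eq:R}
2\langle R(X_1,X_2)X_3,W\rangle=\nabla^2g_{23}(X_1,W)-\nabla^2g_{13}(X_2,W)+X_3F+Q,
\end{equation}
where $|Q|\le C|\nabla^2v|(|\nabla^2v|+|\nabla^2w|)$. Hence $\|Q\|_{1,B}\le C\mathcal E^{1/2}$.

Apply \eqref{eq:local} to $g_{ab}$ minus its mean over $3B$. The Poincar\'e inequality and \eqref{eq:boch} give $\|\nabla^2g_{ab}\|_{1/2,B}\le C\mathcal E^{1/2}$.

It remains to estimate $\nabla F$. On $6B$ write $g_a=h_a+k_a$, where $h_a$ is harmonic and $k_a\in H_0^1(6B)$. We have $\|\Delta k_a\|_{1,6B}\le C\mathcal E^{1/2}$. By \eqref{eq:stamp} and \eqref{eq:local},
\[
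\|\nabla k_a\|_{1,6B}+\|\nabla^2k_a\|_{1/2,B}\le C\mathcal E^{1/2}.
\]
So $F'=X_2k_1-X_1k_2$ satisfies $\|F'\|_{1,3B}\le C\mathcal E^{1/2}$. Since $|\nabla F'|\le C(|\nabla^2k|+|\nabla^2v||\nabla k|)$, it also satisfies $\|\nabla F'\|_{1/2,B}\le C\mathcal E^{1/2}$.

Now consider
\[
F''=F-F'=\langle X_2,\nabla h_1\rangle-\langle X_1,\nabla h_2\rangle .
\]
Since $|F|\le C|\nabla^2v|$, we have $\|F''\|_{1,3B}\le C\mathcal E^{1/2}$. By the maximum principle $|h_a|\le C$, so $|\nabla h_a|\le C$ on $5B$. The first paragraph of the proof then gives $\|\Delta F''\|_{1,3B}\le C\mathcal E^{1/2}$. By \eqref{eq:local}, $\|\nabla F''\|_{1,B}\le C\mathcal E^{1/2}$. All the terms in \eqref{eq:R} are now bounded as required.
\end{proof}

In the remaining proofs we apply Lemma \ref{lem:all} with $\eps=\eps_0$ and a small dimensional $\eta$, and $\delta$ is the resulting constant. Outside the thin set, the gradients of the components of the splitting map are then almost orthonormal.

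\begin{proof}[Proof of Theorem \ref{thm:inter}]
Let $B\in\mathfrak B$ be $(m+1,\delta)$-split, of radius $r$, and take $u$ and $E$ from Lemma \ref{lem:all}. On $B\setminus E$ we can test $\mathcal K_{m+1}$ on the plane spanned by the $\nabla u_a$. Lemma \ref{lem:curv}, rescaled and applied to the components of $u$, gives
\[
\|\mathcal K_{m+1}1_{B\setminus E}\|_{1/2,B}\le Cr^{-2}.
\]
Since $r^{m-n}\le Cr^m/\vol(B)$, Proposition \ref{prop:main} applies to $\varphi=\mathcal K_{m+1}^{(n-m)/2}$ with $q=1/(n-m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part (1).} Let $v:B_{100}(x)\to\R^{n-1}$ be any harmonic map with $|\nabla v|\le C_0$, and put
\[
T_v=\sum_{a,b,c}|R(\nabla v_a,\nabla v_b)\nabla v_c|+\sum_a|\Ric(\nabla v_a,\cdot)| .
\]
We first show that, for some $p_1=p_1(n)>0$,
\begin{equation}\label{eq:T}
\|T_v\|_{p_1,B_1(x)}\le\frac C{\vol(B_1(x))}.
\end{equation}
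Let $\Ric^+=\Ric+(n-1)g$ and $e=1+|\nabla^2v|^2+\sum_a\Ric^+(\nabla v_a,\nabla v_a)$. By Bochner's formula $\fint_{B_{10}(x)}e\le C$. Put $\varphi=T_v/(\mathcal Me)^{1/2}$.

Let $B\in\mathfrak B$ be $(n,\delta)$-split, of radius $r$. Take the map $w$ to $\R^n$ and the thin set $E$ from Lemma \ref{lem:all}. On $B\setminus E$ the vectors $\nabla w_l$ form an almost orthonormal basis. After rescaling $B$ to unit size, Lemma \ref{lem:curv} applies with $\mathcal E\le Cr^2\fint_{10B}e$. Scaling back,
\[
\|T_v1_{B\setminus E}\|_{1/2,B}\le Cr^{-1}\Big(\fint_{10B}e\Big)^{1/2}.
\]
By \eqref{eq:max}, $\|\varphi1_{B\setminus E}\|_{1/2,B}\le Cr^{-1}\le Cr^{n-1}/\vol(B)$. So Proposition \ref{prop:main} applies to $\varphi$ with $m=n-1$. H\"older's inequality and \eqref{eq:max} then give \eqref{eq:T}.

Next let $B\in\mathfrak B$ be $(n-1,\delta)$-split, and take $v$ and $E$ from Lemma \ref{lem:all}. At a point of $B\setminus E$, let $H$ be the hyperplane spanned by the $\nabla v_a$, with orthonormal basis $e_a$ and unit normal $\nu$. The components of $\Rm$ with at least three indices in $H$ are bounded by $CT_v$. So are the remaining ones, because
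\[
\Rm(e_a,\nu,\nu,e_b)=\Ric(e_a,e_b)-\sum_c\Rm(e_a,e_c,e_c,e_b).
\]
Thus $|\Rm|\le CT_v$ on $B\setminus E$. The rescaled form of \eqref{eq:T} gives
\[
\big\||\Rm|\,1_{B\setminus E}\big\|_{p_1,B}\le\frac{Cr^{n-2}}{\vol(B)} .
\]
Proposition \ref{prop:main}, with $\varphi=|\Rm|$ and $m=n-2$, proves (1).

\medskip\noindent\emph{Part (2).} Let $B\in\mathfrak B$ be $(n-3,\delta)$-split, and take $u$ and $E$ from Lemma \ref{lem:all}. By Bochner's formula, $\fint_{10B}|\nabla^2u|^2\le Cr^{-2}$.

At a point of $B\setminus E$, let $H$ be the span of the $\nabla u_a$. Every component of $\Rm$ with an index in $H$ is bounded by $C|\nabla^3u|$. The restriction of $\Rm$ to the three-dimensional space $H^\perp$ is determined by its own Ricci contraction. That contraction differs from $\lambda g$ by components with an index in $H$. Hence
\[
|\Rm|\le C\big(|\nabla^3u|+|\lambda|\big)\qquad\text{on }B\setminus E .
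\]
We have $\lambda^2\le Cr^{-4}\le Cr^{n-4}/\vol(B)$. So Theorem \ref{thm:third}, rescaled to $B$, gives for some $q=q(n)>0$
\[
\big\||\Rm|^2\,1_{B\setminus E}\big\|_{q,B}\le\frac{Cr^{n-4}}{\vol(B)} .
\]
Proposition \ref{prop:main}, with $\varphi=|\Rm|^2$ and $m=n-4$, proves (2). Both estimates remain true when $p$ is decreased, so one exponent serves for both.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Suppose $|\Rm|\ge L$ on a fraction $\gamma$ of the volume of $B_R(x)$. Theorem \ref{thm:main} gives $\gamma^{1/p}L\vol(B_R(x))\le CR^{n-2}$. In the Ricci-flat case it gives $\gamma^{1/p}L^2\vol(B_R(x))\le CR^{n-4}$; this is vacuous for $n=3$, where $M$ is flat. Both assertions follow.
\end{proof}

\end{document}
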